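\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\title[The depth of central $k$-transversals]{The depth of central $k$-transversals: a logarithmic loss suffices, and a power of it is necessary}
\author{Claude}
\date{Autonomous unpublished manuscript}

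\begin{document}

\begin{abstract}
A $k$-flat has \textit{depth} at least $\delta$ in a finite set $X\subset\R^d$ when it is a transversal to all convex sets containing more than $(1-\delta)|X|$ points of $X$. In 2008 Bukh, Matou\v{s}ek, and Nivasch conjectured that depth $(k+1)/(k+d+1)$ can always be attained. We prove their conjecture up to a factor $O(\log(2d/k))$ for all $1\leq k<d$. We also show that it has the wrong order of magnitude whenever $k\to\infty$ and $k=d^{o(1)}$. It can be too large by a factor $(\log d)^{1/2-o(1)}$, and for large $d$ there are sets in which every $k$-flat has depth $O(\sqrt{k}\log^3k/d)$.
\end{abstract}

\maketitle

\section{Introduction}

By Helly's theorem \cite{Hel}, the existence of a point common to a finite family $\F$ of convex sets in $\R^d$ is decided by its subfamilies of size $d+1$. Much of geometric transversal theory grew from the question of Vincensini \cite{Vin} about what happens when the point is replaced by a \textit{$k$-transversal}, that is, a $k$-flat meeting every member of $\F$. For hyperplanes, an answer was reached in the work of Hadwiger \cite{Had} and of Goodman, Pollack, and Wenger \cite{GP,Wen,PW}. McGinnis \cite{McG}, in search of a condition for flats of smaller dimension, obtained one for complex hyperplanes. McGinnis and Sadovek \cite{MS} then characterized the families that have a $k$-transversal, for every $k$ and over both fields.

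These characterizations compare $\F$ with an auxiliary point configuration, and they leave a basic quantitative question unanswered: how much easier is it to meet a family with a $k$-flat than with a point? The standard test case is the family of convex sets that contain most of a given point set $X$. The \textit{depth} of a flat in $X$ is the smallest fraction of $X$ found in a closed halfspace containing the flat. Helly's theorem, applied after a projection, gives the following.

\begin{theorem}[Rado \cite{Rad}]\label{thm:rado}
Every finite set in $\R^d$ has a $k$-flat of depth at least $1/(d-k+1)$.
\end{theorem}

The central transversal theorem of \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV} and Dol'nikov \cite{Dol}, which is the main application in \cite{MS}, attains the same depth for $k+1$ sets at once. For $k\leq d/2$ this is within a factor of two of the depth guaranteed for a point. For a single set, a $k$-flat was expected to do about $k$ times better.

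\begin{conjecture}[Bukh, Matou\v{s}ek, and Nivasch \cite{BMN}]\label{conj}
Every finite set in $\R^d$ has a $k$-flat of depth at least $(k+1)/(k+d+1)$.
\end{conjecture}

The cases $k=0$ and $k=d-1$ are classical, and the case $k=d-2$ was proved in \cite{BMN}. Bukh and Nivasch \cite{BN} showed that the value could not be increased for $k=1$. Klartag's theorem on nearly radial marginals \cite{Kla} gives depth $1/2-o(1)$ when $d-k$ is fixed and $d\to\infty$. For all $0<k<d-1$, Magazinov and P\'or \cite{MP} added $1/(3(d-k+1)^3)$ to Rado's bound, and Blagojevi\'c, Karasev, and Magazinov \cite{BKM} extended this to several sets. To our knowledge, no improvement of Rado's bound by even a constant factor was available for $k\leq d/2$ and large $d$.

We determine the optimal depth for all $k$ and $d$ up to a logarithmic factor, by showing that depth of order $k/(d\log(2d/k))$ is always attainable. Our main theorem shows that the logarithm cannot be replaced by a constant, or by $(\log d)^{\beta}$ for any $\beta<1/2$. In high dimensions it shows that the advantage of a $k$-flat over a point is at most $k^{1/2+o(1)}$, where Conjecture \ref{conj} predicts $k+1$. The precise statements are in Section \ref{sec:main}.

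\section{Deep flats revisited}\label{sec:flats}

We first translate depth into the language of transversals. Throughout, $0\leq k<d$, point sets may have repeated points, and $c_0,c_1,C,C_1$ and all implied constants are positive and absolute. Logarithms without a base are natural.

\begin{definition}
Let $c(d,k)$ be the largest $\delta$ such that every finite nonempty $X\subset\R^d$ has a $k$-flat of depth at least $\delta$.
\end{definition}

A flat that misses a polytope lies in a closed halfspace that also misses it. Hence, for a $k$-flat $T$ and a number $b\geq0$,
\begin{equation}\label{eq:equiv}
\begin{gathered}
\text{every closed halfspace containing $T$ has more than $b$ points of $X$}\\
\iff\quad T\cap\conv(X\setminus A)\neq\emptyset\ \text{ for all $A\subset X$ with $|A|\leq b$.}
\end{gathered}
\end{equation}
So $c(d,k)$ is the exact threshold in the following sufficient condition: if each member of a family $\F$ of convex sets contains more than a fraction $1-c(d,k)$ of some fixed finite set, then $\F$ has a $k$-transversal.

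The largest depth of a $k$-flat does not increase under a sufficiently small perturbation of $X$. Indeed, if sets $X_m\to X$ have flats $T_m$ satisfying the second condition in \eqref{eq:equiv}, then a subsequence of the $T_m$ converges to a flat satisfying it for $X$. Since we may also repeat all points equally often, $c(d,k)$ is unchanged if we consider only sets in general position with as many points as we like. In particular, allowing an additive error of $O(1)$ points in Conjecture \ref{conj}, as in \cite{BN}, makes no difference below.

Finally, let $X$ be the vertex set of a simplex. In barycentric coordinates, a $k$-flat spans a linear space of dimension $k+1$, on which some $k+1$ of the coordinates vanish simultaneously only at the origin. The flat therefore misses the face spanned by the other vertices, and
\begin{equation}\label{eq:simplex}
c(d,k)\leq\frac{k+1}{d+1}.
\end{equation}

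\section{Main results}\label{sec:main}

We begin with the existence statement.

\begin{theorem}\label{thm:lower}
For all $1\leq k<d$,
\[
c(d,k)\geq\frac{c_0}{d}\max\left\{\frac{k}{\log(2d/k)},\ (\log k)^{1/5}\right\}.
\]
\end{theorem}

Thus Conjecture \ref{conj} holds up to a constant factor when $k$ is proportional to $d$. For smaller $k$ the situation is different.

\begin{theorem}[Main theorem]\label{thm:main}
For all integers $D\geq2$, $k\geq2D^2$, and $d\geq k^{8D^2}$,
\[
c(d,k)\leq C\,\frac{\log^3D}{D}\cdot\frac kd .
\]
\end{theorem}

\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}[\rm(i)]
\item If $k\to\infty$ and $k=d^{o(1)}$, then $d\,c(d,k)\to\infty$ and $d\,c(d,k)=o(k)$.
\item If $k\geq8$ and $d\geq k^{4k}$, then $c(d,k)=O(\sqrt k\log^3k/d)$.
\item The maximum over $k$ of the ratio of $(k+1)/(k+d+1)$ to $c(d,k)$ is at least $(\log d)^{1/2-o(1)}$ and at most $O(\log d)$.
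\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds on $c(d,k)$ come from Theorems \ref{thm:rado} and \ref{thm:lower}. For the upper bounds, let $D$ be the integer part of $\min\{\sqrt{k/2},\sqrt{\log d/(8\log k)}\}$ in Theorem \ref{thm:main}, and in (iii) take $k=\lfloor\log d\rfloor$.
\end{proof}

\begin{remark}
Both theorems remain true, with other constants, for complex $k$-flats in $\mathbb C^d$ and real halfspaces, the setting of \cite{McG,SS}. A real $k$-flat lies in a complex $k$-flat, and the latter is a real $2k$-flat. So the optimal complex depth is between $c(2d,k)$ and $c(2d,2k)$.
\end{remark}

Besides standard facts about convex sets, the proofs use the following three results. We write $\avg$ for the average over a finite set.

\begin{theorem}[Forster \cite{For}]\label{thm:forster}
Let $V\subset\R^n$ be a finite set of at least $n$ vectors, any $n$ of which are linearly independent. There is an invertible linear map $L$ such that the unit vectors $u_x=Lx/|Lx|$ satisfy $\avg_{x\in V}u_xu_x^{\top}=I/n$.
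\end{theorem}

\begin{theorem}[Gordon \cite{Gor}]\label{thm:gordon}
Let $\Omega\subset S^{n-1}$ be compact and nonempty, and let the matrix $\Gamma\in\R^{k\times n}$ and the vector $g\in\R^n$ have independent standard Gaussian entries. Then
\[
\E\min_{v\in\Omega}|\Gamma v|\geq\frac{k}{\sqrt{k+1}}-\E\max_{v\in\Omega}\langle g,v\rangle .
\]
\end{theorem}

\begin{theorem}[Finner \cite{Fin}]\label{thm:finner}
Suppose that finitely many events $\mathcal E_j$ are determined by subsets of a finite collection of independent random variables, and that each variable belongs to at most two of these subsets. Then $\Prob(\bigcap_j\mathcal E_j)\leq\prod_j\Prob(\mathcal E_j)^{1/2}$.
\end{theorem}

\section{Finding a deep flat}\label{sec:lower}

Put $n=d+1$, and let $X\subset\R^d$ be a set of more than $n$ points in general position. We identify $\R^d$ with the hyperplane $x_n=1$ of $\R^n$ and apply Theorem \ref{thm:forster}. This position was also the starting point in \cite{Kla}. For $v\in\R^n$ let $f_v(x)=\langle u_x,v\rangle$, so that
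\begin{equation}\label{eq:iso}
\avg f_vf_w=\langle v,w\rangle/n .
\end{equation}
Let $\bar u=\avg u_x$. The vector $L^{-1}\bar u$ has positive last coordinate. Hence each $(k+1)$-dimensional linear space $U\ni\bar u$ gives a $k$-flat $L^{-1}U\cap\R^d$. Every closed halfspace containing this flat contains the set $\{x\in X:f_v(x)\geq0\}$ for some unit vector $v\perp U$, and for such $v$ we have $\avg f_v=0$.

For the first bound we choose $U$ at random. The estimate is of the kind familiar from random sections of the cross-polytope \cite{GG} and from random projections of the simplex \cite{DT}. The point is that \eqref{eq:iso} makes it available for every $X$.

\begin{proof}[Proof of the first bound in Theorem \ref{thm:lower}]
It is enough to show that $c(d,k)\geq\delta$ whenever $0<\delta\leq1/e$ and $30n\delta\log(1/\delta)\leq k$. Let
\[
\Omega=\{v\in S^{n-1}:\avg|f_v|\leq2\sqrt{\delta/n}\}.
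\]
Suppose that $v\perp\bar u$ is a unit vector and $f_v$ is positive on at most $\delta|X|$ points. Then $\avg|f_v|=2\avg(f_v)_+\leq2\sqrt{\delta/n}$ by the Cauchy--Schwarz inequality, so $v\in\Omega$. It therefore suffices to find a $k\times n$ matrix whose kernel misses $\Omega$, and to let $U$ contain its rows and $\bar u$. We may assume $\Omega\neq\emptyset$.

Let $\ell=\sqrt{2\log(1/\delta)}$. Using \eqref{eq:iso} and $|f_g|\leq\ell+(|f_g|-\ell)_+$, we get for all $v\in\Omega$
\[
\langle g,v\rangle=n\avg f_gf_v\leq2\ell\sqrt{n\delta}+\sqrt n\,\bigl(\avg(|f_g|-\ell)_+^2\bigr)^{1/2}.
\]
Each $f_g(x)$ is a standard Gaussian variable, so $\E(|f_g(x)|-\ell)_+^2\leq e^{-\ell^2/2}=\delta$. Consequently
\[
\E\max_{v\in\Omega}\langle g,v\rangle\leq(2\ell+1)\sqrt{n\delta}<\sqrt{15n\delta\log(1/\delta)}\leq\sqrt{k/2}\leq\frac{k}{\sqrt{k+1}},
\]
and Theorem \ref{thm:gordon} provides the matrix.
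\end{proof}

The second bound matters only when $k$ is very small compared to $d$. It is obtained by iterating the next lemma.

\begin{lemma}\label{lem:caps}
Let $X$ be as above, let $s\geq1$, and let $J\geq1$ be an integer. There are a point $z\in\R^d$ and sets $Z_1,\dots,Z_J\subset X$, each of size at most $C_1(s^9/J+s^6/n)|X|$, with the following property. If a closed halfspace $H\ni z$ has at most $s|X|/n$ points of $X$, then it has at least $c_1s^{-3}|X|/n$ points of some $Z_i$.
\end{lemma}

\begin{proof}
Let $z$ be the point given by $U=\R\bar u$, and put $\alpha=1/(4s)$. We use twice that if numbers not exceeding $1$ have average at least $\beta>0$, then at least a fraction $\beta/2$ of them are at least $\beta/2$.

Given $H$, take a unit vector $v\perp\bar u$ with $\{f_v\geq0\}\subset H$. Since $|f_v|\leq1$, we have $\avg(f_v)_+=\frac12\avg|f_v|\geq1/(2n)$. So $Y=\{f_v\geq\alpha\}\subset H$ has at least $|X|/(4n)$ points. The vector $m_Y=\avg_{x\in Y}u_x$ has length at least $\alpha$. With $w_Y=m_Y/|m_Y|$, at least $\alpha|X|/(8n)$ points satisfy $\langle u_x,w_Y\rangle\geq\alpha/2$.

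Among all vectors $w_Y$ arising in this way, choose a maximal family $w_1,\dots,w_m$ with pairwise inner products at most $\alpha^2/8$. If a unit vector has inner product at least $\alpha/2$ with $r$ of them, then $(r\alpha/2)^2\leq r+r^2\alpha^2/8$, so $r\leq8/\alpha^2$. Double counting gives $m\leq64n/\alpha^3$. By \eqref{eq:iso}, each cap $\{x\in X:\langle u_x,w_l\rangle\geq\alpha^3/16\}$ has at most $256\alpha^{-6}|X|/n$ points. By maximality, every $Y$ satisfies $\langle m_Y,w_l\rangle\geq\alpha^3/8$ for some $l$, so the corresponding cap contains at least a fraction $\alpha^3/16$ of $Y$. Divide the caps into $J$ groups of at most $m/J+1$ each, and let $Z_i$ be the union of the $i$th group.
\end{proof}

\begin{proof}[Proof of the second bound in Theorem \ref{thm:lower}]
By Theorem \ref{thm:rado} we may assume that $k$ is large. Let $s=(\log k)^{1/5}$, let $\tau=\lfloor s^4/c_1\rfloor+1$, and assume $|X|>2n$. Since $n>k$, we can choose $2\leq J=O(s^{13})$ with $C_1(s^9/J+s^6/n)\leq1/(2\tau)$.

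Build a $J$-ary tree of height $\tau$ with root $X$ as follows. At each internal node $X'$, apply Lemma \ref{lem:caps} to $X'$, and let the children be the sets $X'\setminus Z_i$. Every node has at least $|X|/2$ points. There are at most $J^\tau\leq k$ internal nodes, so some $k$-flat $T$ contains all of their points $z$.

Suppose that a closed halfspace $H\supset T$ has at most $s|X|/(2n)$ points of $X$. From every internal node we can then pass to a child while removing at least $c_1s^{-3}|X|/(2n)$ points of $H$. After $\tau$ steps we have removed more points than $H$ contains. Hence $T$ has depth greater than $s/(2n)$.
\end{proof}

\section{Sets with no deep flat}\label{sec:upper}

We now prove Theorem \ref{thm:main}. By \eqref{eq:simplex} we may assume that $D$ exceeds a large absolute constant. Put
\[
p=D/d,\qquad\theta=D^{-3}.
\]
A \textit{$p$-random} subset contains each element independently with probability $p$.

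Our points will be the vectors $e_i+e_j\in\R^d$, where $ij$ runs over the edges of a random graph on $[d]=\{1,\dots,d\}$ with degrees about $D$. A deep flat must meet their convex hull after any small set of edges is deleted. Deleting the edges at a vertex forces one coordinate to vanish. A volume argument shows that on a suitable part of the flat the coordinates fall into few classes of comparable functions, so such a deletion makes a whole class small. When almost all neighbors of a vertex are small, its own class can be made small by deleting very few edges. To withstand this, the flat must arrange that the class of a vertex strongly restricts the classes of its neighbors. A random graph admits no such arrangement.

\subsection{The graph}

Fix an alphabet consisting of one label $0$ of weight $0$ and, for each $h=1,\dots,D$, exactly $k^{3h}$ labels of weight $h$. One label of weight $1$ is called $*$. The \textit{weight} $w(\lambda)$ of a labeling $\lambda$ of $[d]$ is the sum over all vertices of the weights of their labels. A vertex is \textit{marked} if its label is neither $0$ nor $*$. The \textit{pattern} of a set of vertices is the multiset of its labels.

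Given a graph $G$ on $[d]$ and a marked vertex $j$, let $\pi_j(\lambda)$ be the probability that a $p$-random subset of $[d]\setminus\{j\}$ has the same pattern as the neighborhood $N(j')$ in $G$ of some vertex $j'$ with $\lambda(j')=\lambda(j)$.

\begin{lemma}\label{lem:graph}
There is a graph $G$ on $[d]$ with the following properties.
\begin{enumerate}[\rm(a)]
\item At least $dD/4$ edges have both ends of degree at most $2D$.
\item Every nonempty set $U$ of at most $\theta d$ vertices spans fewer than $2|U|$ edges.
\item If $w(\lambda)\geq\theta d/2$ and all marked vertices have degree at most $2D$, then
\[
\prod_{j\text{ marked}}\pi_j(\lambda)\geq k^{-18w(\lambda)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Include each edge independently with probability $p$. We show that each property fails with probability at most $1/4$.

With probability at least $7/8$ there are at least $dD/3$ edges. By Chernoff's bound, the expected number of edges with an end of degree above $2D$ is at most $dDe^{-D/3}$. Markov's inequality now handles (a). The probability that (b) fails is at most
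\[
\sum_{1\leq u\leq\theta d}\Bigl(\frac{ed}{u}\Bigr)^u\Bigl(\frac{eup}{4}\Bigr)^{2u}\leq\sum_{u\geq1}\Bigl(\frac{e^3}{8D}\Bigr)^u\leq\frac14 .
\]

For (c), fix an integer $w\geq\theta d/2$. The number of labelings of weight $w$ is at most
\[
k^{6w}\Bigl(1+\sum_{h\geq1}k^{3h}k^{-6h}\Bigr)^d\leq k^{6w}e^{2d/k^3}\leq k^{7w}.
\]
Call a set of pairs, each consisting of a label and a pattern of size at most $2D$, a \textit{table}. The number of such pairs is at most
\[
k^{(3D+1)(2D+1)}\leq k^{7D^2}\leq\theta d/2\leq w,
\]
because $d\geq k^{8D^2}$. So there are at most $k^w$ tables.

For a fixed labeling and table, and a marked vertex $j$, let $\mathcal E_j$ be the event that $\lambda(j)$ and the pattern of $N(j)$ form a pair in the table. This event depends only on the edges at $j$. If $\prod_j\Prob(\mathcal E_j)<k^{-18w}$, then by Theorem \ref{thm:finner} the events $\mathcal E_j$ all occur with probability less than $k^{-9w}$.

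Now if (c) fails for $\lambda$, take the table of all pairs that occur at marked vertices of $G$. For this table $\Prob(\mathcal E_j)=\pi_j(\lambda)$, and $G$ belongs to every $\mathcal E_j$. Thus (c) fails with probability at most $\sum_{w\geq1}k^{8w}k^{-9w}\leq1/4$.
\end{proof}

\subsection{Two lemmas}

For a nonempty family $\DD$ of subsets of $[d]$, let $\dist(S,\DD)=\min_{Z\in\DD}|S\setminus Z|$. The next inequality is proved by Talagrand's induction method \cite{Tal}. It is close in spirit to the bicriterion inequality of \cite{AGP}.

\begin{lemma}\label{lem:conc}
Let $\DD$ be nonempty and closed under taking subsets, and let $1\leq\omega<1/p$. If $S$ is a $p$-random and $W$ is an $\omega p$-random subset of $[d]$, then
\[
\E\,\omega^{\dist(S,\DD)}\leq1/\Prob(W\in\DD).
\]
\end{lemma}

\begin{proof}
Keeping $p$ fixed, we induct on the size of the ground set, the empty case being trivial. Fix an element $x$, and let
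\[
\DD_0=\{Z\in\DD:x\notin Z\},\qquad\DD_1=\{Z\setminus\{x\}:x\in Z\in\DD\}\subset\DD_0 .
\]
Let $q>0$ and $q\sigma$ be the probabilities that $W\setminus\{x\}$ lies in $\DD_0$ and in $\DD_1$, so that $0\leq\sigma\leq1$. Then $\Prob(W\in\DD)=q(1-\omega p(1-\sigma))$.

Put $S'=S\setminus\{x\}$. If $x\notin S$, then $\dist(S,\DD)=\dist(S',\DD_0)$. If $x\in S$, then $\dist(S,\DD)$ is at most $1+\dist(S',\DD_0)$, and it is at most $\dist(S',\DD_1)$ when $\DD_1\neq\emptyset$. By induction,
\[
\E\,\omega^{\dist(S,\DD)}\leq\frac{1-p+p\min\{\omega,1/\sigma\}}{q}\leq\frac{1+\omega p(1-\sigma)}{q}\leq\frac1{\Prob(W\in\DD)}.\qedhere
\]
\end{proof}

The second lemma produces the classes of coordinates. It is a packing argument like the one for Macbeath regions in cap coverings \cite{BL}, arranged so that the losses are polynomial in the dimension. Recall the classical fact that
\begin{equation}\label{eq:centroid}
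\begin{gathered}
\text{a nonnegative linear function on a $\kappa$-dimensional convex body}\\
\text{is at most $\kappa+1$ times its value at the centroid.}
\end{gathered}
\end{equation}

Let $B\subset\R^d_{\geq0}$ be a compact convex set with $0\in B$ and $1\leq\dim B\leq k+1$, and let $\eta>0$. For a compact convex set $F$ with $0\in F\subset B$, and for $\eps>0$, define
\begin{equation}\label{eq:phi}
\Phi(F)=\log_k\frac{\vol(F+\eta B)}{\vol(\eta B)},\qquad
h_j(F,\eps)=\bigl\lfloor\Phi(F)-\Phi(F\cap\{y_j\leq\eps\})\bigr\rfloor ,
\end{equation}
where volume is taken in the span of $B$. The function $\Phi$ is monotone and takes values between $0$ and
\[
\Phi_0=(k+1)\log_k(1+1/\eta).
\]
Put $M=2k(k+1)(k+2)$.

\begin{lemma}\label{lem:classes}
Fix $F$ and $\eps$, and write $h_j=h_j(F,\eps)$. Let $I\subset[d]$ be such that $y_j\leq\eps$ on $\eta B$ for all $j\in I$.
\begin{enumerate}[\rm(a)]
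\item If $j\in I$ and $h_j=0$, then $y_j\leq M\eps$ on $F$.
\item For each $h\geq1$, the set $\{j\in I:h_j=h\}$ can be partitioned into at most $2k^{h+1}$ classes, each containing a representative $\rho$, such that for every $j$ in the class of $\rho$ and all $y\in F$,
\[
y_j\leq M\max\{y_\rho,\eps\}\quad\text{and}\quad y_\rho\leq M\max\{y_j,\eps\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P=F+\eta B$, and for $j\in I$ let $P_j=(F\cap\{y_j\leq\eps\})+\eta B\subset P$. Then $y_j\leq2\eps$ on $P_j$, and $\vol P_j>k^{-h_j-1}\vol P$. For a convex body $K\subset P$ with centroid $z$, let $K'=(1-\xi)K+\xi z\subset K$, where $\xi=1/(k(k+1))$. Note that $\vol K'\geq(1-1/k)\vol K$. We claim that
\begin{equation}\label{eq:core}
K'\cap P_j\neq\emptyset\quad\Longrightarrow\quad y_j\leq M\eps\text{ on }K .
\end{equation}
Indeed, a point $x$ of the intersection satisfies $\xi z_j\leq x_j\leq2\eps$, and \eqref{eq:centroid} applies.

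If $h_j=0$, then $\vol P'+\vol P_j>\vol P$. So $P'$ meets $P_j$, and \eqref{eq:core} gives (a).

For (b), choose a maximal set of indices $\rho\in I$ with $h_\rho=h$ whose sets $P_\rho'$ are pairwise disjoint. By volume there are at most $2k^{h+1}$ of them. Assign each $j$ to a $\rho$ for which $P_j'$ meets $P_\rho'$. By \eqref{eq:core}, for $y\in F$ the inequality $y_\rho\leq\eps$ implies $y_j\leq M\eps$, and the same holds with $j$ and $\rho$ exchanged. If $y_\rho>\eps$, apply this to $(\eps/y_\rho)y\in F$ to get $y_j\leq My_\rho$. The other inequality is symmetric.
\end{proof}

\subsection{Proof of the main theorem}

Take $G$ from Lemma \ref{lem:graph}, let $E$ be the set of its edges with both ends of degree at most $2D$, and let
\[
X=\{e_i+e_j:ij\in E\}\subset\R^d .
\]
Then $|X|\geq dD/4$. For $A\subset E$ let $\mathcal C(A)$ be the convex cone generated by the points $e_i+e_j$ with $ij\in E\setminus A$. Checking the generators shows that
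\begin{equation}\label{eq:hall}
0\leq y_j\leq\sum_{i:\,ij\in E\setminus A}y_i\qquad\text{for all $y\in\mathcal C(A)$ and $j\in[d]$.}
\end{equation}

We fix the parameters
\begin{gather*}
r=\lceil\log_2(k(k+2))\rceil,\qquad m=\lceil\log_2(2D^4)\rceil+1,\\
\eps_t=\frac{(2DM^3)^{t-m}}{2M}\quad(1\leq t\leq m),\qquad\eta=\frac{\eps_1}{(k+2)(2D)^r},\\
\omega=\frac{k}{D^2}\geq2,\qquad R=\frac{\log_k\omega}{300},\qquad a=8k+\frac{\Phi_0}{R},\qquad b=ma+7(k+1).
\end{gather*}
Since $m=O(\log D)$ and $r=O(\log k)$, we have $\log_k(1/\eta)=O(\log D)$. Also $1/R=300(1+2\log D/\log\omega)=O(\log D)$. Therefore $b=O(k\log^3D)$, and Theorem \ref{thm:main} follows once we show that every $k$-flat lies in a closed halfspace with at most $b$ points of $X$. Suppose, for a contradiction, that the $k$-flat $T$ does not.

\medskip\noindent\textit{Step 1: a convex body in the span of $T$.}
Let $\Lambda$ be the closed convex cone of all vectors in the linear span of $T$ that belong to $\mathcal C(A')$ whenever $|A'|\leq7$. Let $|A|\leq ma$. By \eqref{eq:equiv}, any $k+1$ of the sets
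\[
T\cap\conv\{e_i+e_j:ij\in E\setminus(A\cup A')\},\qquad|A'|\leq7,
\]
have a common point. By Helly's theorem in $T$, all of them do. Hence
\begin{equation}\label{eq:helly}
\Lambda\cap\mathcal C(A)\neq\{0\}\qquad\text{whenever }|A|\leq ma .
\end{equation}

For $y\in\Lambda$ and $v>0$, let $U(v)=\{j:y_j\geq v\}$. Every $j\in U(v)$ has at least $8$ neighbors in $U(v/(2D))$, since otherwise deleting the edges to those neighbors would violate \eqref{eq:hall}. So $U(v/(2D))$ spans at least $4|U(v)|$ edges, and Lemma \ref{lem:graph}(b) gives
\begin{equation}\label{eq:double}
|U(v)|\leq\tfrac12|U(v/(2D))|\qquad\text{whenever }|U(v/(2D))|\leq\theta d .
\end{equation}

Let $Q(y)$ be the $(\lfloor\theta d\rfloor+1)$th largest coordinate of $y$. Applying \eqref{eq:double} with $v$ equal to the smallest positive coordinate shows that $Q>0$ on $\Lambda\setminus\{0\}$. As $Q$ is continuous and homogeneous, the set
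\[
B=\conv\{y\in\Lambda:Q(y)\leq1\}
\]
is compact. It contains $0$, and $1\leq\dim B\leq k+1$. We use this $B$ in \eqref{eq:phi}.

If $y\in\Lambda$ and $Q(y)\leq1$, then $r$ applications of \eqref{eq:double} show that at most $2^{-r}\theta d$ coordinates of $y$ exceed $(2D)^r$. Write the centroid of $B$ as a convex combination of $k+2$ such vectors. Call a vertex $j$ \textit{regular} if none of them has $j$th coordinate above $(2D)^r$. At most $\theta d/k$ vertices are irregular. For regular $j$, \eqref{eq:centroid} gives $y_j\leq\eps_1$ on $\eta B$. So Lemma \ref{lem:classes} applies to the set of regular vertices at every threshold $\eps_t$.

\medskip\noindent\textit{Step 2: choosing the edges to delete first.}
For $A\subset E$ put $F(A)=B\cap\mathcal C(A)$ and
\[
\Phi(A)=\Phi(F(A)),\qquad h_j^t(A)=h_j(F(A),\eps_t),\qquad H_t(A)=\sum_{j\text{ regular}}h_j^t(A).
\]
Call $A$ \textit{stable} if
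\[
\Phi(A)-\Phi(A')\leq R\,|A'\setminus A|\qquad\text{whenever }A\subset A'\subset E .
\]
Any $A$ can be made stable by adding at most $\Phi_0/R$ edges: take a superset $A'$ that minimizes $\Phi(A')+R|A'|$. We may thus define
\[
u_t=\min\{H_t(A):A\text{ is stable and }|A|\leq ta\},\qquad1\leq t\leq m .
\]

We claim that
\begin{equation}\label{eq:range}
\theta d/2\leq u_t\leq Dd .
\end{equation}
Let $A$ be stable with $|A|\leq ta$. Deleting the at most $2D$ edges of $E$ at $j$ forces $y_j=0$, so $h_j^t(A)\leq2DR\leq D$ for every $j$. This gives the upper bound. By \eqref{eq:helly}, $F(A)$ contains a vector $y$ with $Q(y)=1$. At least $\theta d/2$ regular vertices $j$ have $y_j\geq1>M\eps_t$, and for these $h_j^t(A)\geq1$ by Lemma \ref{lem:classes}(a). This proves \eqref{eq:range}.

Since $2^{m-1}\geq2D/\theta$, there is a $t<m$ with $u_{t+1}\geq u_t/2$. Fix this $t$, write $u=u_t$, and fix a stable set $A$ with $|A|\leq ta$ and $H_t(A)=u$.

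Apply Lemma \ref{lem:classes} to $F(A)$ and $\eps_t$, and define a labeling $\lambda$ as follows. Irregular vertices get the label $*$, and regular vertices with $h_j^t(A)=0$ get the label $0$. Each class with $h_j^t(A)=h\geq1$ gets its own label of weight $h$, different from $*$. There are enough labels because $2k^{h+1}<k^{3h}$. We have
\begin{equation}\label{eq:weight}
\theta d/2\leq u\leq w(\lambda)\leq u+\theta d/k\leq2u .
\end{equation}
A vertex $j$ of degree above $2D$ in $G$ has $y_j=0$ on $B$, so it is not marked. Thus Lemma \ref{lem:graph}(c) applies to $\lambda$. We will show that its conclusion fails.

\medskip\noindent\textit{Step 3: the labels restrict the neighborhoods.}
An \textit{extension} is a stable set $A'\supset A$ with $|A'|\leq(t+1)a$. For an extension $A'$, let $Z(A')$ consist of the vertices labeled $0$, together with all classes whose representative has no edge in $E\setminus A'$. Membership in $Z(A')$ depends only on the label of a vertex. Since $F(A')\subset F(A)$, Lemma \ref{lem:classes} gives
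\begin{equation}\label{eq:small}
y_i\leq M\eps_t\qquad\text{for all $i\in Z(A')$ and $y\in F(A')$.}
\end{equation}

We claim that if $j$ and $j'$ are marked vertices with the same label, then
\begin{equation}\label{eq:key}
h_j^{t+1}(A')\leq R\,|N(j')\setminus Z(A')| .
\end{equation}
Obtain $A''$ from $A'$ by adding the edges of $E$ that join $j'$ to vertices outside $Z(A')$. By \eqref{eq:hall} and \eqref{eq:small}, $y_{j'}\leq2DM\eps_t$ on $F(A'')$. Passing through the common representative of $j$ and $j'$, we get $y_j\leq2DM^3\eps_t=\eps_{t+1}$ on $F(A'')$. Hence $h_j^{t+1}(A')\leq\Phi(A')-\Phi(A'')$, and \eqref{eq:key} follows from the stability of $A'$.

For marked $j$ and $g=1,\dots,D$, define
\[
\DD_{j,g}=\{S:S\subset Z(A')\text{ for some extension $A'$ with }h_j^{t+1}(A')\geq g\}.
\]
Suppose that $\DD_{j,g}\neq\emptyset$. If $S$ has the same pattern as $N(j')$ for some $j'$ with $\lambda(j')=\lambda(j)$, then $|S\setminus Z(A')|=|N(j')\setminus Z(A')|$ for every extension $A'$. So $\dist(S,\DD_{j,g})\geq g/R$ by \eqref{eq:key}. This distance is monotone in $S$, so $\pi_j(\lambda)$ is at most the probability that a $p$-random subset of $[d]$ has distance at least $g/R$ from $\DD_{j,g}$. Let $W$ be an $\omega p$-random subset of $[d]$. By Lemma \ref{lem:conc} and Markov's inequality,
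\begin{equation}\label{eq:pi}
\pi_j(\lambda)\leq\frac{\omega^{-g/R}}{\Prob(W\in\DD_{j,g})}=\frac{k^{-300g}}{\Prob(W\in\DD_{j,g})}.
\end{equation}

\medskip\noindent\textit{Step 4: the restriction is too strong.}
The expected size of $W$ is $k/D$, and its expected number of irregular vertices is at most $\theta/D\leq1/4$. So with probability at least $1/2$, the set $W$ has at most $4k/D$ vertices, all of them regular. In this event, add to $A$ all edges of $E$ at the representatives of the marked vertices of $W$. These are at most $8k$ edges. Then add at most $\Phi_0/R$ further edges to make the set stable. The result is an extension $A'$ with $W\subset Z(A')$.

By the choice of $t$, we have $H_{t+1}(A')\geq u_{t+1}\geq u/2$. By \eqref{eq:small}, the vertices labeled $0$ contribute nothing to this sum. Every other term is at most $D$, as in Step 2. Thus $W\in\DD_{j,g}$ for at least $u/2$ pairs $(j,g)$. Taking expectations,
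\[
\sum_{j\text{ marked}}\ \sum_{g=1}^D\Prob(W\in\DD_{j,g})\geq\frac u4 .
\]

Let $g_j$ be the largest $g$ with $\Prob(W\in\DD_{j,g})\geq k^{-3}$, and let $g_j=0$ if there is none. The terms with $g>g_j$ add up to at most $dDk^{-3}\leq\theta d/16\leq u/8$. Therefore $\sum_jg_j\geq u/8$. By \eqref{eq:pi} we have $\pi_j(\lambda)\leq k^{-297g_j}$, which is also true when $g_j=0$. Together with \eqref{eq:weight}, this gives
\[
\prod_{j\text{ marked}}\pi_j(\lambda)\leq k^{-297u/8}<k^{-36u}\leq k^{-18w(\lambda)}.
\]
This contradicts Lemma \ref{lem:graph}(c), and Theorem \ref{thm:main} is proved.\qed

\begin{remark}
Two gaps remain. The exponent of $\log d$ in Corollary \ref{cor}(iii) is located only between $1/2$ and $1$. For fixed large $k$ and $d\to\infty$, the quantity $d\,c(d,k)$ is located only between $(\log k)^{1/5}$ and $\sqrt k\log^3k$, up to constants, and we do not know whether it grows as a power of $k$.
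\end{remark}

\end{document}
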